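\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hh}{\mathtt{h}}
\newcommand{\QO}{\mathrm{Q}\Omega}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\pq}{[\![q]\!]}
\newcommand{\Lq}{(\!(q)\!)}

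\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum oriented cohomology of flag varieties]{Quantum oriented cohomology of flag varieties \\ and the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F43, 14M15, 14N35, 55N22, 14E15}
\maketitle
\tableofcontents

\section{Introduction}

Let $\hh$ be an equivariant oriented cohomology theory over $\CC$, and let $G$ be a simple simply connected group with a maximal torus $T$, a Borel subgroup $B$ and a parabolic subgroup $P$, where $T\subset B\subseteq P$. We deform the ring $\hh_T(G/P)$ by means of rational curves, and we prove that for $P=B$ the deformed ring is a completed localization of the $\hh$-homology ring of the affine Grassmannian. Thus Peterson's principle ``quantum equals affine'' holds for every oriented theory, and in particular for algebraic cobordism with integral coefficients.

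Calm\`es, Zainoulline and Zhong \cite{CZZ} describe $\hh_T(G/P)$ through restriction to fixed points and the push-pull operators of the simple roots. We show that the quantum ring has a description of the same kind, in which the affine simple root supplies one more operator.
\medskip

The paper contains the following results.
\begin{enumerate}
\item Theorem \ref{ring_theo} constructs an associative quantum product on $\hh_T(G/P)\pq$ from desingularized spaces of stable maps. For Chow groups and $K$-theory it is the usual one.
\item Theorem \ref{action_theo} makes the push-pull operators of the affine root system act on this ring after $q$ is inverted. Theorem \ref{hom_theo} deduces a ring homomorphism $\Psi$ from the homology of the affine Grassmannian.
\item Theorem \ref{main_theo}, the main result, shows that for $G/B$ the map $\Psi$ becomes an isomorphism after localization and completion.
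\item Theorem \ref{fixed_theo} deforms restriction to fixed points to an embedding of the quantum ring of any $G/P$, and determines the image after $q$ is inverted.
\item Theorem \ref{res_theo}, on which the others depend, constructs a functorial resolution of quotient singularities that commutes with products.
\end{enumerate}

Section \ref{prelim_sec} fixes notation and Section \ref{res_sec} constructs the resolution. In Section \ref{product_sec} we factor the curve counts into contributions of the two poles of $\PP^1$, which gives associativity. In Section \ref{affine_sec} we repeat this computation for a single pencil of $G$-bundles on $\PP^1$ and obtain the affine operator. The last two sections derive the two descriptions of the quantum ring.
\medskip

Three features of Chow groups and $K$-theory are lost for a general formal group law. First, spaces of stable maps are orbifolds, and these have no evident integral fundamental class. One can resolve their coarse spaces, but the class then depends on the resolution, and gluing formulas require the resolution of a product to be the product of the resolutions. Second, the class of a normal crossing divisor involves the whole formal group law, which complicates degeneration arguments. We avoid these arguments by localizing with respect to rotation of the curve. Third, there are no preferred Schubert classes \cite{BE}. Our isomorphism matches Bott--Samelson classes with a basis of $\hh_T(G/B)$ only up to higher order terms in $q$, and a completion enters. In this respect it is less precise than the two classical theorems. The ring we obtain for $G/B$ is independent of the resolution, but we do not claim this for the individual curve counts.
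\medskip

We now turn to earlier work. The isomorphism for ordinary cohomology is due to Peterson, with a published proof by Lam and Shimozono \cite{LS}. Its $K$-theoretic form was conjectured in \cite{LLMS} and proved by Kato \cite{Ka}; see \cite{FGLX} for a recent application. Chow \cite{Ch} and Chow--Leung \cite{CL} gave proofs by counting sections of flag bundles, following Seidel and Savelyev. For general $\hh$, the affine side was studied by Zhong \cite{Zh} and by Xiong, Zainoulline and Zhong \cite{XZZ}.

On the quantum side, Coates and Givental \cite{CG} treat cobordism with rational coefficients, and Abouzaid, McLean and Smith \cite{AMS} treat Morava-local theories. The idea of obtaining integral cobordism-valued invariants from functorial resolution is due to Abouzaid and Bai \cite{AB}. We know of no earlier comparison of the two sides for an arbitrary formal group law. Our use of graph spaces follows Givental \cite{Gi}. The action of translations is modelled on shift operators \cite{BMO,Ir}, and the action of the affine nil-Hecke algebra on ordinary quantum cohomology is the subject of \cite{GMP}.

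\section{Oriented cohomology and the Peterson algebra}\label{prelim_sec}

This section collects the known facts that we use.

\medskip

Let $\Lambda$ be the character lattice of $T$, $\Lambda^\vee$ the coroot lattice, $W$ the Weyl group, $\alpha_1,\dots,\alpha_r$ the simple roots and $\theta$ the highest root. Let $F$ be the universal formal group law over the Lazard ring $\LL$, and let $\Omega_T$ be equivariant algebraic cobordism, completed as in \cite[\S2]{CZZ}. Then $S=\Omega_T(\pt)$ is a power series ring over $\LL$, topologically generated by the first Chern classes $x_\lambda$ of the characters $\lambda$. In particular it is a domain. Let $Q$ be obtained from $S$ by inverting $x_\alpha$ for all roots $\alpha$.

Put $X=G/P$. Let $W_P$ be the Weyl group of $P$ and $\Sigma_X$ the set of positive roots outside its Levi subgroup. The fixed points are indexed by $w\in W/W_P$, and the tangent space at $w$ has Euler class $e_w=\prod_{\alpha\in\Sigma_X}x_{-w\alpha}$. By \cite[\S\S8, 9]{CZZ}:
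\begin{itemize}
\item $\Omega_T(X)$ is a free $S$-module, with a basis of Bott--Samelson classes;
\item restriction to fixed points $a\mapsto(a_w)$ is injective, and is bijective after tensoring with $Q$;
\item the pairing $\int_X ab=\sum_w a_wb_w/e_w$ is perfect.
\end{itemize}
Left translation gives an action of $W$, with $(ua)_w=u(a_{u^{-1}w})$. The push-pull operators
\begin{equation}\label{Y_eq}
Y_i=\frac1{x_{-\alpha_i}}+\frac1{x_{\alpha_i}}\,s_i
\end{equation}
preserve $\Omega_T(X)$, since they compute push-forward along $P_{\alpha_i}\times^BX\to X$.

\begin{rem}\label{universal_rem}
All our constructions use only pull-backs and push-forwards between smooth projective varieties, so they make sense for any theory $\hh$ as in \cite{CZZ}. By the universality of $\Omega$ \cite{LM}, applied to finite-dimensional Borel constructions, the resulting structure constants are the images of the universal ones under $S\to\hh_T(\pt)$. We therefore work with $\Omega$, and pass to $\hh$ by extension of scalars.
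\end{rem}

Let $\TT=T\times\Gm$, with character lattice $\Lambda\oplus\ZZ\delta$. The second factor acts trivially on $X$, and it rotates $\PP^1$ so that the coordinate function $z$ has weight $\delta$. Thus $T_0\PP^1$ has weight $-\delta$. Put $\hat S=\Omega_\TT(\pt)$ and let $K$ be its fraction field. We have $\Omega_\TT(X)=\hat S\otimes_S\Omega_T(X)$ and $\hat S/(x_\delta)=S$.

Let $\Wa=\Lambda^\vee\rtimes W$. The translation $t_\mu$ is represented by the loop $z^\mu$. It acts on characters, and hence on $\hat S$ and $K$, by
\[
t_\mu(\lambda)=\lambda+\langle\lambda,\mu\rangle\delta,\qquad t_\mu(\delta)=\delta .
\]
The affine simple root is $\alpha_0=\delta-\theta$, with reflection $s_0=t_{-\theta^\vee}s_\theta$. Formula \eqref{Y_eq} also defines $Y_0$.

After setting $\delta=0$, the group $\Wa$ acts on the group ring $Q[\Lambda^\vee]=\bigoplus_\mu Q\,t_\mu$. Translations act by multiplication and $W$ acts on both $Q$ and $\Lambda^\vee$.

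\begin{defi}
The \emph{formal Peterson algebra} $\cP$ is the smallest $S$-submodule of $Q[\Lambda^\vee]$ that contains $1$ and is stable under $Y_0,\dots,Y_r$.
\end{defi}

For $\mu\in\Lambda^\vee$, choose a reduced word $(i_1,\dots,i_l)$ of the shortest element of $t_\mu W$ and put $\xi_\mu=Y_{i_1}\cdots Y_{i_l}(1)$. Let $Z_\mu\to\Gr=G(\!(z)\!)/G[\![z]\!]$ be the corresponding Bott--Samelson resolution of the closure of the Iwahori orbit of $z^\mu$. The coefficient of $t_\nu$ in $\xi_\mu$ is the sum of the inverse tangent Euler classes of the fixed points of $Z_\mu$ over $z^\nu$. It vanishes unless $z^\nu$ lies in this closure, and it is a unit of $Q$ for $\nu=\mu$.

\begin{prop}[see \cite{Zh,XZZ}]
The module $\cP$ is a subring of $Q[\Lambda^\vee]$, and the $\xi_\mu$ form an $S$-basis of it.
\end{prop}

Indeed, localization identifies $\cP$ with the equivariant complex bordism of $\Gr$. The basis comes from the cell decomposition, and the product is the Pontryagin product of the based loop group of a maximal compact subgroup of $G$.

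Write $\mu\ge\lambda$ if $\mu-\lambda$ is a sum of simple coroots, and let $|\mu|$ be the sum of the coordinates of $\mu$ in the simple coroots. Let $\mu^-$ be the antidominant element of $W\mu$, so that $w\mu\ge\mu^-$ for all $w$. Put
\[
\cP_\lambda=\bigoplus_{\mu^-\ge\lambda}S\,\xi_\mu=\cP\cap\bigoplus_{\mu^-\ge\lambda}Q\,t_\mu .
\]
The two descriptions agree by the triangularity above, because the $G[\![z]\!]$-orbits of the points $z^\mu$ with $\mu^-\ge\lambda$ form a closed set. The second description shows that $\cP_\lambda\cP_{\lambda'}\subseteq\cP_{\lambda+\lambda'}$.

\section{A multiplicative resolution of singularities}\label{res_sec}

Here we construct the resolution and use it to integrate over orbifolds. Varieties are quasi-projective and may be disconnected.

\begin{theo}\label{res_theo}
One can assign to each variety $Y$ with quotient singularities a projective resolution $\Res(Y)\to Y$, which is an isomorphism over the smooth locus, in such a way that
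\begin{enumerate}
\item[(a)] $\Res(Y')=Y'\times_Y\Res(Y)$ for every smooth morphism $Y'\to Y$;
\item[(b)] $\Res(Y\times Y')=\Res(Y)\times\Res(Y')$.
\end{enumerate}
\end{theo}

\begin{proof}
We use Hironaka's theorem in the following form \cite{BM}. Every variety has a resolution by a sequence of blow-ups with centers over the singular locus, and this sequence commutes with smooth morphisms up to empty blow-ups.

Near any point, $Y$ is \'etale locally isomorphic to $V/H\times\Aff^m$, where $H\subset\mathrm{GL}(V)$ is finite without reflections and $V^H=0$. The pair $(V,H)$ is unique up to isomorphism \cite{Pr}. Call it the \emph{type} of the point, and call $\dim V$ its \emph{rank}. Only finitely many types occur in $Y$, and smooth morphisms preserve types. The points of type $\tau$ form a locally closed set $Y_\tau$, and all other points near $Y_\tau$ have smaller rank. A nontrivial type is \emph{prime} if it is not a product $(V\oplus V',H\times H')$ of two nontrivial types. Every type is a product of prime types.

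Fix a total order on the prime types along which the rank does not decrease. We treat the prime types in this order, doing nothing for those that do not occur. Suppose that the types before $\tau$ have produced projective birational maps $\tilde Y\to Y$ that satisfy (a) and (b) and are isomorphisms over the smooth locus $Y_{\mathrm{sm}}$. Suppose also that $\tilde Y$ is smooth over each point whose type is a product of prime types preceding $\tau$.

Let $U\subseteq Y$ be the open set consisting of $Y_\tau$ and the points of smaller rank. The singularities of $\tilde Y|_U$ lie over $Y_\tau$, and hence so do the centers of its Hironaka resolution. All points of type $\tau$ have the same local model up to a smooth factor. So each center meets the fiber over each point of $Y_\tau$, and the number of centers depends only on $\tau$. Perform these blow-ups in turn over the whole of $Y$, replacing each center by its schematic closure.

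Property (a) is preserved, since schematic closures and blow-ups commute with flat base change. For (b), suppose that before one of these blow-ups the space over $Y\times Y'$ is $\tilde Y\times\tilde Y'$. Let $Z$ and $Z'$ be the next centers for $Y$ and $Y'$, before taking closures. As $\tau$ is prime,
\[
(Y\times Y')_\tau=(Y_\tau\times Y'_{\mathrm{sm}})\sqcup(Y_{\mathrm{sm}}\times Y'_\tau).
\]
By functoriality the next center for the product is $(Z\times Y'_{\mathrm{sm}})\sqcup(Y_{\mathrm{sm}}\times Z')$. Its closure is $(\bar Z\times\tilde Y')\cup(\tilde Y\times\bar Z')$. If $I$ and $I'$ are the ideals of $\bar Z$ and $\bar Z'$, this union has ideal
\[
(I\boxtimes\cO)\cap(\cO\boxtimes I')=I\boxtimes I'.
\]
The blow-up of this ideal is the product of the two blow-ups. This proves (b).

The new space is smooth over $Y_\tau$. Nothing has changed over points of earlier prime type, as these are not in the closure of $Y_\tau$. By (a) and (b), the new space is smooth over every point whose type is a product of prime types up to $\tau$. This completes the induction.
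\end{proof}

We fix such a procedure. By (a), actions of algebraic groups lift to $\Res(Y)$.

An \emph{orbifold} is a smooth separated Deligne--Mumford stack $\cM$ of finite type with quasi-projective coarse space $|\cM|$. Suppose that $\TT$ acts on $\cM$ and that $|\cM|^\TT$ is projective. Let $a$ be an equivariant cobordism class pulled back from a smooth variety along an equivariant map. We put
\[
\int_\cM a=\sum_{C}\int_C\frac{a|_C}{e(N_C)}\in K,
\]
where $C$ runs over the components of the fixed locus of $\Res(|\cM|)$ and $N_C$ is the normal bundle. If $|\cM|$ is projective, the localization formula says that this is the push-forward of $a$ from $\Res(|\cM|)$ to the point, so that \emph{it lies in $\hat S$}. (As $\LL$ is torsion free, that formula follows by Riemann--Roch from the one for rational Chow groups.)

By Theorem \ref{res_theo}(b), these integrals are multiplicative for products of orbifolds. For a representation $V$ without zero weight, $\int_V1=1/e(V)$.

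\begin{lem}\label{normal_lem}
Suppose that all fixed points of $\cM$ lie in a disjoint union of proper, smooth, $\TT$-stable closed substacks $\cF_j$. Let $\cN_j$ be the total space of the graded bundle associated with an equivariant filtration of the normal bundle of $\cF_j$ by subbundles. Then
\[
\int_\cM a=\sum_j\int_{\cN_j}a|_{\cF_j}.
\]
\end{lem}

\begin{proof}
Let $\mathcal D\to\Aff^1$ be a smooth $\TT$-invariant morphism from an orbifold. In a chart at any point, the function to $\Aff^1$ is invariant under the stabilizer and has nonzero differential. It is therefore one of a system of linearizing coordinates. So $|\mathcal D|\to\Aff^1$ is \'etale locally a product. By Theorem \ref{res_theo}(a), the map $\Res(|\mathcal D|)\to\Aff^1$ is smooth, and its fibers are the resolutions of the fibers. If moreover $|\mathcal D|^\TT$ is proper over $\Aff^1$, then the fixed loci of these resolutions form a smooth projective family. The integrals over all fibers then agree.

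We may shrink $\cM$ and assume that there is a single $\cF$. Apply the above to the deformation to the normal bundle of $\cF$, and then to the deformation of that bundle to $\cN$. The normal weights at fixed points of $\cF$ are nonzero, because $\cF$ contains the fixed locus. So in both families the fixed locus is $|\cF|^\TT\times\Aff^1$.
\end{proof}

\section{The quantum product}\label{product_sec}

We now define the product and prove that it is associative.

\medskip

Identify $H_2(X,\ZZ)$ with the quotient of $\Lambda^\vee$ by the coroots of the Levi subgroup. With this identification, the homogeneous line bundle $\cL_\lambda$ with weight $-w\lambda$ at $w$ has degree $\langle\lambda,d\rangle$ on the class $d$. For a module $M$, let $M\pq$ be the module of series $\sum m_dq^d$ over effective classes $d$. Let $M\Lq$ be obtained from it by inverting the monomials $q^d$.

The stack $\cM_{k,d}=\overline{\cM}_{0,k}(X\times\PP^1,(d,1))$ of stable maps is an orbifold with projective coarse space and normal crossing boundary \cite{FP}. For $a_1,\dots,a_k\in\Omega_T(X)$ put
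\[
\langle a_1,\dots,a_k\rangle=\sum_dq^d\int_{\Res(|\cM_{k,d}|)}\prod_{i=1}^k\ev_i^*\bigl(a_i\boxtimes[\pt]\bigr)\ \in S\pq .
\]
By functoriality of $\Res$, these correlators are symmetric and $W$-equivariant. Their constant term is $\int_Xa_1\cdots a_k$. In particular $\langle a,b\rangle$ is a perfect pairing on $\Omega_T(X)\pq$.

\begin{defi}
Let $\QO_T(X)$ be the module $\Omega_T(X)\pq$ with the $S\pq$-bilinear product determined by $\langle a*b,c\rangle=\langle a,b,c\rangle$.
\end{defi}

\begin{rem}
The fiber of $\cM_{3,d}$ over three distinct points of $\PP^1$ is birational to $\overline{\cM}_{0,3}(X,d)$. For $d\neq0$, the fiber of $\cM_{2,d}$ over two distinct points maps onto $\overline{\cM}_{0,2}(X,d)$ with general fiber a rational curve. Quotient singularities are rational. So for Chow groups and for $K$-theory the resolution has no effect, and we obtain the usual small quantum products.
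\end{rem}

For lists $\ba=(a_1,\dots,a_k)$ and $\bb=(b_1,\dots,b_l)$ in $\Omega_\TT(X)$, define $\langle\ba\,|\,\bb\rangle\in\hat S\pq$ in the same way, using the $\TT$-equivariant insertions $a_i\boxtimes[0]$ and $b_j\boxtimes[\infty]$. Modulo $x_\delta$ this is $\langle a_1,\dots,a_k,b_1,\dots,b_l\rangle$.

Next we describe the contribution of one pole. If $d\ne0$ or $k\ge2$, let $\cF_{k,d,w}$ be the fiber over $w$ of the last evaluation map on $\overline{\cM}_{0,k+1}(X,d)$. It is an orbifold, because this map is $G$-equivariant. Let $\mathcal T$ be the tangent line at the last marked point, and let $\cN^0_{k,d,w}$ be the total space of $T_0\PP^1\otimes(\cO\oplus\mathcal T)$ over $\cF_{k,d,w}$.

In the two remaining cases $\cF_{k,0,w}$ is a point. We let $\cN^0_{0,0,w}$ be a point, and $\cN^0_{1,0,w}=T_0\PP^1$ with $\ev_1=w$. Put
\[
V^0(\ba)_w=\sum_dq^d\int_{\cN^0_{k,d,w}}\ \prod_{i=1}^kx_{-\delta}\,\ev_i^*(a_i).
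\]
Define $\cN^\infty$ and $V^\infty$ in the same way, with $T_\infty\PP^1$ and $x_\delta$. We view $V^0(\ba)$ and $V^\infty(\bb)$ as elements of
\[
\cV=\bigoplus_{w\in W/W_P}K\Lq,\qquad\text{with the pairing}\quad(f,g)=\sum_w\frac{f_wg_w}{e_w}.
\]

\begin{prop}\label{factor_prop}
We have $\langle\ba\,|\,\bb\rangle=\bigl(V^0(\ba),V^\infty(\bb)\bigr)$.
\end{prop}

\begin{proof}
A stable map in $\cM_{k+l,d}$ has one component that is a section of $X\times\PP^1\to\PP^1$. The rest consists of trees contained in fibers. If the stable map is $\TT$-fixed, then the section is constant with value some $w$, and all trees and marked points lie over $0$ and $\infty$.

Fix $w$ and the distribution of the degree and the marked points between the two poles. The stable maps with these data form a smooth closed substack $\cF$. These substacks are disjoint and contain all fixed points. The integrand restricts to zero on $\cF$ unless the first $k$ points lie over $0$ and the other $l$ over $\infty$. In that case $\cF=\cF_{k,d',w}\times\cF_{l,d'',w}$.

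Near $\cF$, let $\mathcal B$ be the boundary stratum on which the nodes lying on the section persist. Its normal bundle is the sum of the lines smoothing these nodes. On $\cF$ these are $T_0\PP^1\otimes\mathcal T$ and $T_\infty\PP^1\otimes\mathcal T$, when the nodes are present. The stack $\mathcal B$ maps smoothly to the space of sections together with the positions of their special points, and $\cF$ is a fiber of this map. So the normal bundle of $\cF$ in $\mathcal B$ is constant. It is the sum of $T_0\PP^1$ and $T_\infty\PP^1$, when the special points are present, and of the tangent space $T_wX$ to the space of sections.

The associated graded normal bundle of $\cF$ therefore has total space
\begin{equation}\label{normal_eq}
\cN^0_{k,d',w}\times\cN^\infty_{l,d'',w}\times T_wX .
\end{equation}
The formula follows from Lemma \ref{normal_lem} and the multiplicativity of integrals.
\end{proof}

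Put $H=\Omega_\TT(X)\Lq$. Lists of length one give $\hat S\Lq$-linear maps $V=V^0$ and $V^\infty$ from $H$ to $\cV$. The constant term of each is restriction to fixed points. So both are injective, and their matrices are invertible over $K\pq$.

\begin{lem}\label{lattice_lem}
If $f\in\cV$ satisfies $(f,V^\infty(b))\in\hat S\Lq$ for all $b\in\Omega_\TT(X)$, then $f\in V(H)$.
\end{lem}

\begin{proof}
The pairing $\langle a\,|\,b\rangle$ is perfect, so there is $a\in H$ with $\langle a\,|\,b\rangle=(f,V^\infty(b))$ for all $b$. By Proposition \ref{factor_prop}, the element $f-V(a)$ is orthogonal to all $V^\infty(b)$. These span $\cV$, so $f=V(a)$.
\end{proof}

By the lemma, for every list $\ba$ there is a unique $m(\ba)\in H$ with $V^0(\ba)=V(m(\ba))$. It involves no negative powers of $q$. By Proposition \ref{factor_prop},
\begin{equation}\label{merge_eq}
\langle\ba\,|\,\bb\rangle=\langle m(\ba)\,|\,\bb\rangle\qquad\text{for every list }\bb.
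\end{equation}

\begin{theo}\label{ring_theo}
The product $*$ is commutative and associative, and it has a unit $\mathbf e$. Modulo $q$ it is the product of $\Omega_T(X)$, and $\mathbf e\equiv1$.
\end{theo}

\begin{proof}
Commutativity and the constant term are clear from the definition. Reduce \eqref{merge_eq} modulo $x_\delta$. Taking $\bb$ of length one shows that $m(a,b)$ reduces to $a*b$. Taking $\bb$ of length two then gives
\[
\langle a,b,c,c'\rangle=\langle a*b,c,c'\rangle=\langle(a*b)*c,c'\rangle .
\]
The left side is symmetric, so $*$ is associative. Let $\mathbf e$ be the reduction of $m(\emptyset)$. Then $\langle b,c\rangle=\langle\mathbf e,b,c\rangle$, which means that $\mathbf e*b=b$.
\end{proof}

\section{The affine push-pull operator}\label{affine_sec}

In this section we let $\Wa$ act on $\cV$ and show that $V(H)$ is stable under $Y_0$.

\medskip

For $\mu\in\Lambda^\vee$ put
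\[
\gamma_{w,\mu}=\prod_{\alpha\in\Sigma_X}\ \prod_{j=1}^{\langle w\alpha,\mu\rangle}x_{-w\alpha-j\delta},
\]
where for $n<0$ the product $\prod_{j=1}^n$ means the inverse of $\prod_{j=n+1}^0$. For $f\in\cV$ and $u\in W$ define
\begin{equation}\label{shift_eq}
(uf)_w=u(f_{u^{-1}w}),\qquad(t_\mu f)_w=q^{w^{-1}\mu}\,\gamma_{w,\mu}^{-1}\,t_\mu(f_w).
\end{equation}
On the right, $u$ and $t_\mu$ act on the coefficients and fix $q$. Since $\gamma_{w,\mu+\nu}=\gamma_{w,\mu}\,t_\mu(\gamma_{w,\nu})$ and $u(\gamma_{u^{-1}w,\mu})=\gamma_{w,u\mu}$, this is a semilinear action of $\Wa$. So $Y_0,\dots,Y_r$ act on $\cV$.

Let $L\subset G(\CC[z^{\pm1}])\rtimes\Gm$ be generated by $\TT$ and the root subgroups $U_{\pm\alpha_0}$. Put $B_0=\TT U_{\alpha_0}$ and $\Gamma=L/B_0\cong\PP^1$. The group $L$ acts on $X\times\CC^*$, and the action of $B_0$ extends to $X\times\Aff^1$. Glue
\[
L\times^{B_0}(X\times\Aff^1)\quad\text{to}\quad\Gamma\times X\times(\PP^1\setminus0)\quad\text{by}\quad[g,p]\mapsto(gB_0,gp).
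\]
The result is a smooth projective $\TT$-variety $E\to\Gamma\times\PP^1$. It is the $X$-bundle associated with the $G$-bundle $\mathcal E$ defined by the same gluing.

The fiber $E_\infty$ over $\infty$ is $\Gamma\times X$. The fiber $E_0$ over $0$ is $L\times^{B_0}X$, where $B_0$ acts through $\TT$. Thus $a\in\Omega_\TT(X)$ induces a class $\tilde a\in\Omega_\TT(E_0)$. Over the fixed point $y\in\{1,s_0\}$ of $\Gamma$, the fiber of $E_0$ is $X$ with all characters twisted by $y$, and $\tilde a$ restricts to the twist of $a$.

Consider stable maps of genus zero to $E$ whose degree over $\Gamma\times\PP^1$ is $(0,1)$. The line bundles $\cL_\lambda$ induce line bundles on $E$, and these assign a degree $d\in H_2(X,\ZZ)$ to each such map.

\begin{lem}\label{smooth_lem}
Every such stable map $f\colon C\to E$ satisfies $H^1(C,f^*T_E)=0$.
\end{lem}

\begin{proof}
Let $g\in\Gamma$ be the image of $C$. The vertical tangent bundle $T^v$ is a quotient of the pull-back of $\operatorname{ad}\mathcal E$. So $H^1(\PP^1,\operatorname{ad}\mathcal E_g)$ surjects onto $H^1(C,f^*T^v)$. The pull-backs of $T_\Gamma$ and $T_{\PP^1}$ to $C$ have no $H^1$. It therefore suffices to show that the Kodaira--Spencer map $T_g\Gamma\to H^1(\PP^1,\operatorname{ad}\mathcal E_g)$ is surjective.

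If $g\ne s_0$, then $g$ is represented in $U_{-\alpha_0}\subset G(\CC[z^{-1}])$, so $\mathcal E_g$ is trivial and the target is zero. For $g=s_0$ the root line bundles have degrees $\langle\alpha,\theta^\vee\rangle$. Exactly one of these is less than $-1$, and it equals $-2$. So the target is one-dimensional and comes from the subgroup $\mathrm{SL}_2$ of the root $\theta$. Near $s_0$ the family is induced from this subgroup, with transition matrices
\[
\begin{pmatrix}1&0\\cz&1\end{pmatrix}\begin{pmatrix}0&-z^{-1}\\z&0\end{pmatrix}=\begin{pmatrix}0&-z^{-1}\\z&-c\end{pmatrix},\qquad c\in\CC .
\]
This is the universal extension of $\cO(1)$ by $\cO(-1)$, whose Kodaira--Spencer map is nonzero.
\end{proof}

Hence these stable maps form orbifolds with projective coarse spaces and normal crossing boundary. Define $\langle\ba\,|\,\bb\rangle^E$ by integrating over them. The insertions are the push-forwards to $E$ of the classes $\tilde a_i$ on $E_0$ and of the classes $b_j$ on $E_\infty$. Each coefficient of this series lies in $\hat S$.

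\begin{prop}\label{twisted_prop}
We have $\langle\ba\,|\,\bb\rangle^E=\bigl(Y_0V^0(\ba),V^\infty(\bb)\bigr)$.
\end{prop}

\begin{proof}
We follow the proof of Proposition \ref{factor_prop}. A fixed stable map lies over $y=t_\mu u\in\{1,s_0\}$. Its section is constant in both charts, with value some $w$ at $\infty$ and $u^{-1}w$ at $0$.

Along this section, $\cL_\lambda$ has weight $-w\lambda$ at $\infty$ and weight $-t_\mu w\lambda=-w\lambda-\langle w\lambda,\mu\rangle\delta$ at $0$. So the section has degree $w^{-1}\mu$. In the same way, $T^v$ restricts to a sum of line bundles indexed by $\alpha\in\Sigma_X$, of degrees $n=\langle w\alpha,\mu\rangle$. For $n\ge0$ the space of sections of such a summand has weights $-w\alpha-j\delta$ with $0\le j\le n$. For $n<0$ its $H^1$ has weights $-w\alpha-j\delta$ with $n<j<0$.

By Lemma \ref{smooth_lem}, the space of pairs consisting of a point of $\Gamma$ and a section is smooth. Its tangent space at our pair has class $T_y\Gamma+H^0(T^v)-H^1(T^v)$, and hence Euler class
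\[
y(x_{-\alpha_0})\,e_w\,\gamma_{w,\mu}.
\]
This representation replaces $T_wX$ in \eqref{normal_eq}. The factor at $\infty$ is unchanged. The factor at $0$ is $\cN^0_{k,d',u^{-1}w}$, with its action and its insertions twisted by $y$. The total contribution of $(y,w)$ is therefore
\[
\frac{q^{w^{-1}\mu}\;y\bigl(V^0(\ba)_{u^{-1}w}\bigr)\;V^\infty(\bb)_w}{y(x_{-\alpha_0})\,e_w\,\gamma_{w,\mu}}
=\frac{\bigl(yV^0(\ba)\bigr)_w\,V^\infty(\bb)_w}{y(x_{-\alpha_0})\,e_w}.
\]
Summing over $y$ and $w$ gives the formula.
\end{proof}

\begin{theo}\label{action_theo}
The submodule $V(H)\subset\cV$ is stable under $Y_0,\dots,Y_r$ and under $\Wa$. Through $V$, these operators act on $H$ and on $H/x_\delta H=\QO_T(X)[q^{-1}]$. The resulting action of $W$ is the usual one.
\end{theo}

\begin{proof}
Left translation and the functoriality of $\Res$ give $V(ua)=uV(a)$ for $u\in W$. So $V$ commutes with $Y_1,\dots,Y_r$, which preserve $H$. By Proposition \ref{twisted_prop} and Lemma \ref{lattice_lem}, $Y_0V(a)$ lies in $V(H)$. We have $s_i=x_{\alpha_i}Y_i-x_{\alpha_i}/x_{-\alpha_i}$, and the last fraction belongs to $\hat S$. So $\Wa$ preserves $V(H)$ too. Finally, all these operators commute with $x_\delta$.
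\end{proof}

On $\QO_T(X)[q^{-1}]$ the translations act $S\Lq$-linearly. Define a $Q$-linear map
\[
\Psi\colon Q[\Lambda^\vee]\to Q\otimes_S\QO_T(X)[q^{-1}],\qquad\Psi(t_\mu)=t_\mu(\mathbf e).
\]

\begin{theo}\label{hom_theo}
The translation $t_\mu$ acts as quantum multiplication by $\Psi(t_\mu)$. The map $\Psi$ restricts to a homomorphism of $S$-algebras
\[
\Psi\colon\cP\to\QO_T(X)[q^{-1}]
\]
that commutes with $Y_0,\dots,Y_r$.
\end{theo}

\begin{proof}
Let $b$ be a power of $c_1(\cL_\lambda)$, with $\cL_\lambda$ ample. The classes $\tilde b$ on $E_0$ and $b$ on $E_\infty$ are restrictions of a single class on $E$. Since $[0]\equiv[\infty]$ modulo $x_\delta$, we get $\langle a,b\,|\,c\rangle^E\equiv\langle a\,|\,b,c\rangle^E$. By Propositions \ref{factor_prop} and \ref{twisted_prop}, this reads
\[
\langle Y_0\,m(a,b)\,|\,c\rangle\equiv\langle Y_0a\,|\,b,c\rangle\pmod{x_\delta}.
\]
Thus $Y_0(a*b)=(Y_0a)*b$, and so $s_0$ commutes with multiplication by $b$. The same holds for $W$, which acts by ring automorphisms and fixes $b$. Hence it holds for every $t_\mu$.

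The restrictions of $c_1(\cL_\lambda)$ to the fixed points are distinct, so its powers span $\Omega_T(X)$ over the fraction field of $S$. As $t_\mu$ is $S\Lq$-linear, it commutes with all quantum multiplications. Therefore $t_\mu(a)=t_\mu(\mathbf e)*a$, and $\Psi$ is a ring homomorphism.

Since $W$ fixes $\mathbf e$, the map $\Psi$ commutes with $\Wa$, and hence with every $Y_i$. By Theorem \ref{action_theo}, the preimage of $\QO_T(X)[q^{-1}]$ under $\Psi$ is an $S$-submodule that contains $1$ and is stable under the $Y_i$. It therefore contains $\cP$.
\end{proof}

\section{Quantum equals affine}

We compute the leading terms of $\Psi$ and deduce the main theorem.

\medskip

Let $\lambda\in\Lambda^\vee$ be antidominant with stabilizer $W_P$, and let $\mu^-\ge\lambda$. Then $w^{-1}\mu\ge\lambda$ for every $w$. If $w^{-1}\mu$ and $\lambda$ have the same image in $H_2(X,\ZZ)$, then they are equal. Indeed, their difference is then orthogonal to $\lambda$, while the norm of $\mu$ is at most that of $\lambda$.

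Recall that the constant term of $V$ is restriction to fixed points. So for $a\in\Omega_\TT(X)\pq$ with constant term $a^0$, formula \eqref{shift_eq} gives $t_\mu a\in q^\lambda\,\Omega_\TT(X)\pq$, and
\begin{equation}\label{lead_eq}
(q^{-\lambda}t_\mu a)_w\big|_{q=0}=
\begin{cases}\gamma_{w,\mu}^{-1}\,t_\mu(a^0_w)&\text{if }\mu=w\lambda,\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular $\Psi(\cP_\lambda)\subseteq q^\lambda\,\QO_T(X)$. For $\xi\in\cP_\lambda$, let $\lead(\xi)\in\Omega_T(X)$ be the coefficient of $q^\lambda$ in $\Psi(\xi)$.

Let $\Gr^\lambda$ be the $G[\![z]\!]$-orbit of $z^\lambda$. Among the $\xi_\mu$ with $\mu\in W\lambda$, let $\sigma_\lambda$ be the one belonging to the open Iwahori orbit of $\Gr^\lambda$.

\begin{lem}\label{lead_lem}
The classes $\lead(\xi_\mu)$ with $\mu\in W\lambda$ form an $S$-basis of $\Omega_T(X)$. The class $\lead(\sigma_\lambda)$ is a unit.
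\end{lem}

\begin{proof}
Let $\xi=\sum c_\nu t_\nu\in\cP_\lambda$. Applying \eqref{lead_eq} to $m(\emptyset)$ and setting $\delta=0$ gives
\begin{equation}\label{lead2_eq}
\lead(\xi)_w=c_{w\lambda}\prod_{\alpha\in\Sigma_X}x_{-w\alpha}^{-\langle\alpha,\lambda\rangle}.
\end{equation}
The product is the Euler class of the tangent space of $\Gr^\lambda$ at $z^{w\lambda}$.

The smooth variety $\Gr^\lambda$ is an affine bundle over $G\cdot z^\lambda\cong X$, so $\Omega_T(\Gr^\lambda)=\Omega_T(X)$. Its Iwahori orbits are the preimages of the Schubert cells. For $\mu\in W\lambda$, the open part of $Z_\mu$ over $\Gr^\lambda$ is a projective resolution of the closure of one of these orbits. By \eqref{lead2_eq} and the localization formula, the class of this resolution has the same restrictions to fixed points as $\lead(\xi_\mu)$. So the two classes are equal.

Classes of resolutions of the cell closures are unitriangular with respect to the Bott--Samelson basis, so they form a basis. The class for the open cell is $1$ plus a class supported on smaller cells. The latter is nilpotent modulo the augmentation ideal of $S$. Since $S$ is complete, the sum is a unit.
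\end{proof}

Now let $X=G/B$, so that $H_2(X,\ZZ)=\Lambda^\vee$. Let $S'$ be any commutative $S$-algebra, for example $\hh_T(\pt)$, or $\hh(\pt)$ for the non-equivariant theory. Extension of scalars gives a ring $\cP'=S'\otimes_S\cP$ with submodules $\cP'_\lambda$, a quantum ring
\[
\mathrm Q'=(S'\otimes_S\Omega_T(X))\pq,
\]
and a homomorphism $\Psi\colon\cP'\to\mathrm Q'[q^{-1}]$. Let $(q)\subset\mathrm Q'$ be the ideal of series without constant term.

Fix a regular antidominant $\lambda$ and put $\sigma=\sigma_\lambda$. By Lemma \ref{lead_lem}, $q^{-\lambda}\Psi(\sigma)$ is a unit of $\mathrm Q'$. So $\Psi$ extends to $\cP'[\sigma^{-1}]$. In this localization consider the subring $\cA$ and its ideals $\cA_m$ given by
\[
\cA=\bigcup_{n\ge0}\sigma^{-n}\,\cP'_{n\lambda},\qquad
\cA_m=\bigcup_{n\ge0}\sigma^{-n}\sum_{d\ge0,\ |d|=m}\cP'_{n\lambda+d}.
\]

\begin{theo}\label{main_theo}
For every $m\ge1$, the map $\Psi$ induces an isomorphism $\cA/\cA_m\cong\mathrm Q'/(q)^m$. Hence it induces an isomorphism of $S'$-algebras
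\[
\varprojlim_m\cA/\cA_m\ \cong\ \mathrm Q' .
\]
If no $x_\alpha$ is a zero divisor in $S'$, then $\Psi$ is moreover injective on $\cP'$.
\end{theo}

\begin{proof}
Take $n$ so large that $n\lambda+d$ is regular antidominant for all $d\ge0$ with $|d|\le m$. The $S'$-module
\[
M_n=\cP'_{n\lambda}\Big/\sum_{d\ge0,\ |d|=m}\cP'_{n\lambda+d}
\]
is free on the $\xi_\mu$ with $\mu\in W(n\lambda+d)$, where $d\ge0$ and $|d|<m$. The map $q^{-n\lambda}\Psi$ induces a map $M_n\to\mathrm Q'/(q)^m$. It sends such a $\xi_\mu$ to $q^d\lead(\xi_\mu)$ plus terms of higher order. By Lemma \ref{lead_lem} these images form a basis, so the map is bijective.

Multiplying by the unit $(q^{-\lambda}\Psi(\sigma))^{-n}$, we see that $\xi\mapsto\Psi(\sigma^{-n}\xi)$ is a bijection $M_n\to\mathrm Q'/(q)^m$. These bijections are compatible with the maps $M_n\to M_{n+1}$ given by multiplication by $\sigma$. The direct limit of the $M_n$ is $\cA/\cA_m$. This proves the first two claims.

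Under the last hypothesis, $\cP'$ embeds in $(S'\otimes_SQ)[\Lambda^\vee]$ by triangularity. For $\xi\ne0$, let $o(\xi)$ be the least $|\nu|$ such that $t_\nu$ occurs in $\xi$. For $\sigma$ this minimum is attained only at $\nu=\lambda$, and the coefficient there is a unit by \eqref{lead2_eq}. Hence $o(\sigma^k\xi)=k|\lambda|+o(\xi)$.

Any nonzero $\xi$ lies in some $\cP'_{n\lambda}$. If $\Psi(\xi)=0$, then $\sigma^{-n}\xi\in\cA_m$ for every $m$. This forces $o(\xi)\ge n|\lambda|+m$ for every $m$, which is impossible.
\end{proof}

\begin{cor}
For every oriented theory $\hh$, the equivariant quantum $\hh$-cohomology of $G/B$, as an $\hh_T(\pt)$-algebra filtered by the powers of $(q)$, depends only on the root datum and the formal group law. In particular it does not depend on the procedure $\Res$. The same holds non-equivariantly.
\end{cor}

\section{Restriction to fixed points}

We return to an arbitrary $X=G/P$ and describe its quantum ring as an algebra over the ring of series in $q$. The only input beyond $\cP$ is the vector $J=V^0(\emptyset)$, whose components are $W$-conjugates of a single series.

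\begin{theo}\label{fixed_theo}
For $a\in\Omega_\TT(X)\pq$, the series $V(a)_w/J_w$ can be specialized at $\delta=0$. The specializations $\chi_w$ form an injective homomorphism of $S\pq$-algebras
\[
\chi\colon\QO_T(X)\longrightarrow\prod_{w\in W/W_P}Q\pq,
\]
whose constant term is restriction to fixed points. After $q$ is inverted, its image is the $S\Lq$-span of $\chi\Psi(\cP)$, where
\begin{equation}\label{eigen_eq}
\chi_w\Psi(t_\mu)=q^{w^{-1}\mu}\prod_{\alpha\in\Sigma_X}x_{-w\alpha}^{-\langle w\alpha,\mu\rangle}\cdot\frac{t_\mu(J_w)}{J_w}\bigg|_{\delta=0}.
\end{equation}
\end{theo}

\begin{proof}
Let $\hat Q$ be obtained from $\hat S$ by inverting all $x_{\alpha+j\delta}$, with $\alpha$ a root and $j\in\ZZ$. It is stable under $\Wa$, and $\hat Q/(x_\delta)=Q$. Let $(f_v)$ be the basis of $\hat Q\otimes_{\hat S}\Omega_\TT(X)$ formed by the indicator functions of the fixed points. Fix $w$ and put $\varphi_v=V(f_v)_w/V(f_w)_w$. Then $\varphi_w=1$, and $\varphi_v$ has no constant term for $v\ne w$. We claim that $\varphi_v\in\hat Q\pq$.

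Take $\lambda$ antidominant with stabilizer $W_P$, and put $\mu=w\lambda$. Write $q^{-\lambda}t_\mu f_v=\sum_{v'}A_{v'v}f_{v'}$. By Theorem \ref{action_theo} and \eqref{lead_eq}, the $A_{v'v}$ lie in $\hat Q\pq$. Only $A_{ww}$ has a constant term, namely the unit $\gamma_{w,\mu}^{-1}$. Apply $V$, take the $w$-component, and divide by the equation for $v=w$. This gives
\[
t_\mu(\varphi_v)=\frac{\sum_{v'}A_{v'v}\,\varphi_{v'}}{\sum_{v'}A_{v'w}\,\varphi_{v'}} .
\]
For $v\ne w$, the terms of degree $m$ in $q$ on the right involve only terms of degree less than $m$ of the $\varphi_{v'}$. The claim follows by induction on $m$.

As $J=V(m(\emptyset))$, we have
\[
\frac{V(a)_w}{J_w}=\frac{\sum_va_v\varphi_v}{\sum_vm(\emptyset)_v\varphi_v}\in\hat Q\pq ,
\]
and the constant term of this series is that of $a_w$. So $\chi$ is well defined and injective, and $\chi_w(\mathbf e)=1$. For any $\nu\in\Lambda^\vee$, formula \eqref{shift_eq} gives
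\[
\frac{V(t_\nu a)_w}{J_w}=\frac{(t_\nu J)_w}{J_w}\cdot t_\nu\!\left(\frac{V(a)_w}{J_w}\right).
\]
Set $\delta=0$. The case $a=m(\emptyset)$ yields \eqref{eigen_eq}. By Theorem \ref{hom_theo}, the general case yields
\[
\chi_w(\Psi(t_\nu)*a)=\chi_w(\Psi(t_\nu))\,\chi_w(a).
\]
By Lemma \ref{lead_lem}, $\Psi(\cP)$ spans $\QO_T(X)[q^{-1}]$ over $S\Lq$. Hence $\chi$ is multiplicative and has the stated image.
\end{proof}

\end{document}
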